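# A sign rule for the cohomology of line bundles on spherical varieties

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $X$ be a projective spherical variety. We show that the contribution of a weight to $H^d(X,\mathcal O(E))$ depends only on finitely many signs: its Weyl chamber, and the signs of the orders along the Borel-stable divisors of its translates by the little Weyl group. One finite table therefore gives the cohomology of every divisor on $X$. This extends the theorems of Bott and Demazure to all spherical varieties. We also obtain a product formula for the coefficients that govern cancellation, and a combinatorial criterion for their vanishing. It follows that each $h^d(X,\mathcal O(E))$ is a piecewise quasi-polynomial function of $E$.

We work over $\mathbb C$.

## Introduction

On a flag variety, the cohomology of a line bundle is read off from the Weyl chamber of a weight [Bo]. On a toric variety, the contribution of a monomial depends only on the set of divisors along which it has a pole [De], [EMS]. In both cases infinitely many line bundles are handled by finitely many sign conditions.

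Spherical varieties include both classes. Brion proved vanishing for globally generated bundles and bounded the multiplicities [Br1], [Br3]. Complete formulas are known for group compactifications [Ka], [T1], wonderful varieties of minimal rank [T2], and horospherical varieties [BD].

For special bundles on complete symmetric varieties, Tchoudjem [T3] found the Euler characteristic and an upper bound in each degree. He showed that the bound is attained for $Sp_{2n}/Sp_4\times Sp_{2n-4}$. For complete conics he showed that it can be strict, by computing a differential in coordinates.

Such cancellations are the difficulty. Their coefficients are polynomials in the weight, of unbounded degree. The rank of a matrix of such polynomials has no evident reason to be controlled by linear inequalities. We prove that it is, for every spherical variety, and we identify the inequalities (Theorem 1.1). We also decide which coefficients vanish (Theorem 1.2).

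Section 2 is a homological reduction, based on the Bernstein–Gelfand–Gelfand (BGG) resolution. The main work is in Sections 3 to 6. There we carry the coefficients along the Borel orbits of maximal rank, one simple reflection at a time. This borrows three ideas:

- the conjugation by powers of root vectors of Malikov, Feigin and Fuchs [MFF];
- the dynamical Weyl group [EV];
- Sakellaridis's rank one factorization of $p$-adic intertwining operators along Knop's action [Kn2], [Sa].

Applications are given in Section 7.

## 1. Statement of the main result

### 1.1. Spherical varieties

Let $G$ be a connected reductive group. Passing to a finite cover, we assume it is the product of a torus and a simply connected group. Fix a Borel subgroup $B=TN$, with positive roots $\Phi^+$, half sum $\rho$ and Weyl group $W$. Put
$$w\cdot\nu=w(\nu+\rho)-\rho,\qquad z_\beta(\nu)=\langle\nu+\rho,\beta^\vee\rangle .$$
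Call $\nu$ *regular* if no $z_\beta(\nu)$ is zero. For a regular integral weight, $\nu^+$ is the dominant element of $W\cdot\nu$, and $\ell(\nu)$ is the number of $\beta>0$ with $z_\beta(\nu)<0$. The simple module of highest weight $\mu$ is $V(\mu)$.

Let $X$ be a normal projective spherical $G$-variety, with weight lattice $\Lambda$. Let $\mathcal D$ be the set of $B$-stable prime divisors. Those which are not $G$-stable are the *colors*. Every Weil divisor is equivalent to some $E\in\mathbb Z^{\mathcal D}$. Linearize the sheaves $\mathcal O(D)$, and hence all the $\mathcal O(E)$.

Let $A$ be the lattice of pairs $a=(\nu,E)$ such that $\mathcal O(E)$ has a rational $B$-eigensection $f^a$ of weight $\nu$. This section is unique up to a scalar. Its orders
$$a_D=\operatorname{ord}_D f^a$$
are linear forms on $A$. The pairs with given $E$ form a coset $A_E$ of $\Lambda$. All notation for weights applies to $a$ through its first entry.

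Let $P$ be the stabilizer of the open $B$-orbit, and $L\supset T$ its Levi subgroup. The spherical roots form a base $\Sigma$ of a root system [Br2]. Its Weyl group $W_X$, generated by the $s_\gamma$ for $\gamma\in\Sigma$, is realized as a subgroup of $W$ preserving $\Phi_L^+$ [Kn1], [Kn2]. Its linear action preserves $A$ and its dot action preserves $A_{\mathbb Q}$. The subgroup
$$W'=\{w\in W_X : w\rho-\rho\in\Lambda\}$$
acts freely, by the dot action, on the set $A_E^{\rm reg}$ of regular elements of $A_E$.

### 1.2. The sign rule

**Definition.** The *sign type* $\tau(a)$ of a regular $a\in A$ consists of the Weyl chamber of $a+\rho$ and the set
$$\{(w,D)\in W_X\times\mathcal D : (w\cdot a)_D<0\}.$$

There are finitely many sign types.

**Theorem 1.1.** *There are integers $b^d(\tau)\ge0$, indexed by the degrees and the sign types, such that for every $E$ and every $d$*
$$H^d(X,\mathcal O(E))\simeq\bigoplus_{a\in A_E^{\rm reg}/W'}V(a^+)^{\oplus\, b^d(\tau(a))}.$$
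*More precisely, $b^d(\tau(a))=\dim H^d(K(a))$ for the finite complex $K(a)$ defined below, and the isomorphism class of $K(a)$ depends only on $\tau(a)$.*

**Example:** Let $SL_2$ act on $\mathbb P^1\times\mathbb P^1$. Write $a=(p,q,k)$ for the orders along the two colors and the diagonal. Then $s\cdot a=(-q-1,-p-1,k')$, where $k'=k+p+q+1$. For $p+q\ge0$, the module $V(p+q)$ occurs:

- in $H^0$ if $p,q,k\ge0$;
- in $H^1$ if $\min(p,q)<0$ and $k<0\le k'$;
- in $H^2$ if $p,q\ge0>k'$.

### 1.3. The complex and its coefficients

Fix a very ample linearized sheaf $\mathcal O(1)$, with moment polytope $\Pi$. We may assume that the vertices of $\Pi$ are weights of $B$-eigensections $g_j$. Let $\Pi_D$ be the face on which the order along $D$ is zero, and put
$$\Pi_a=\bigcup_{a_D<0}\Pi_D .$$
Let $C(a)$ be the simplicial cochain complex whose basis is the nonempty sets of vertices lying in no $\Pi_D$ with $a_D<0$. By the nerve theorem, it computes $H^*(\Pi,\Pi_a)$.

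A *cover* $a\to a'$ is a pair of regular elements of $A$ with $a'=s_\beta\cdot a$, $\beta\in\Phi^+$, and $\ell(a')=\ell(a)+1$. Then $a'=a-m\beta$, where $m=z_\beta(a)>0$. The Shapovalov element $\Theta_{\beta,m}(a)\in U(\mathfrak n^-)$, recalled in Section 2, defines a scalar by
$$\Theta_{\beta,m}(a)f^a=c(a,a')f^{a'} .$$
If $c(a,a')\ne0$, every pole of $f^{a'}$ is a pole of $f^a$, so $C(a)\subset C(a')$. Define
$$K(a)=\bigoplus_{b\in W'\cdot a}C(b)[-\ell(b)] .$$
This is the total complex of a double complex. Its second differential is $\pm c(b,b')$ times the inclusion for each cover $b\to b'$, with the signs of the BGG resolution.

Call $\gamma\in\Sigma$ *of type (a)* if it is a multiple of a simple root that moves two colors $D^+,D^-$. For such $\gamma$ and $b\in A_{\mathbb Q}$, put
$$\epsilon_\gamma(b)=\begin{cases}1&\text{if } b_{D^+},b_{D^-}\in\mathbb Z_{\ge0},\\ -1&\text{if } b_{D^+},b_{D^-}\in\mathbb Z_{<0},\\ 0&\text{otherwise.}\end{cases}$$
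For the other spherical roots put $\epsilon_\gamma=0$.

**Theorem 1.2.** *Let $a\to a'=s_\beta\cdot a$ be a cover. If $s_\beta\notin W_X$, then $c(a,a')=0$. Otherwise, choose a reduced palindromic word $s_\beta=s_{\gamma_n}\cdots s_{\gamma_1}$ in $W_X$. Then*
$$c(a,a')\neq0\iff\sum_{i=1}^n\epsilon_{\gamma_i}(s_{\gamma_{i-1}}\cdots s_{\gamma_1}\cdot a)=0 .$$

## 2. Reduction to the moment polytope

Let $M(\nu)$ be the Verma module. On the hyperplane $z_\beta(\nu)=m$, with $m$ a positive integer, the embedding $M(\nu-m\beta)\subset M(\nu)$ is given by an element $\Theta_{\beta,m}(\nu)$ that is polynomial in $\nu$ [Hu, §4.12].

We normalize it so that the character of $U(\mathfrak n^-)$ sending each simple root vector $F_\alpha$ to $1$ takes the value $1$ on it. Maps between two Verma modules are unique up to a scalar. Hence two composites of these embeddings with the same source and target are equal.

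The BGG resolution $C_\bullet(\mu)$ of $V(\mu)$ has terms $\bigoplus_{\ell(w)=j}M(w\cdot\mu)$. Its differentials are these embeddings, with signs independent of $\mu$.

**Proposition 2.1.** *We have $H^d(X,\mathcal O(E))\simeq\bigoplus_{a\in A_E^{\rm reg}/W'}V(a^+)\otimes H^d(K(a))$.*

**Proof:** *Step 1.* Let $D_\bullet=U(\mathfrak g)\otimes_{U(\mathfrak b)}\bigwedge^\bullet(\mathfrak g/\mathfrak b)$ be the standard resolution of $\mathbb C$. We recall why $D_\bullet\otimes V(\mu)$ is homotopy equivalent to $C_\bullet(\mu)$; compare [CD].

Its terms are induced from $\bigwedge^\bullet\mathfrak n^*\otimes V(\mu)$. The coboundary of $\mathfrak n$-cohomology is $B$-equivariant, so it induces a $\mathfrak g$-linear map $h$ of degree one. Filter by the height of weights. On the associated graded, the differential $d$ is the boundary of $\mathfrak n^-$-homology, and $dh+hd$ is Kostant's Laplacian [Ko]. It acts on a subquotient $M(\nu)$ by a nonzero scalar unless $\nu\in W\cdot\mu$.

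So the summands whose central character differs from that of $V(\mu)$ are contractible. The remaining summand is isomorphic to $C_\bullet(\mu)$ by [BGG] and [RC].

*Step 2.* For a $G$-equivariant coherent sheaf $\mathcal F$, let $\check C(\mathcal F)$ be the Čech complex of the affine open sets $\{g_j\ne0\}$. These sets need not cover $X$. Put
$$\mathcal K(\mathcal F)=\operatorname{Tot}\operatorname{Hom}_{\mathfrak g}(D_\bullet,\check C(\mathcal F)).$$
As a $B$-module, each term of $\check C(\mathcal F)$ is a direct limit of character twists of the $G$-modules $H^0(\mathcal F(n))$. Short exact sequences of $G$-modules split. Hence $\mathcal K$ is exact, and the $H^i\mathcal K$ form a $\delta$-functor. The augmentation of $D_\bullet$ gives a natural map $H^0(\mathcal F)^G\to H^0\mathcal K(\mathcal F)$.

Put $R=\bigoplus_{n\ge0}H^0(\mathcal O(n))$. The $R^N$-module $\bigoplus_{n\ge0}H^0(\mathcal F(n))^N$ is finitely generated, and the $g_j$ generate $R^N_+$ up to radical. So, for large $n$, the complex $\check C(\mathcal F(n))^N$ is a resolution of $H^0(\mathcal F(n))^N$, whose weights are dominant.

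By Step 1, for such $n$ and every finite-dimensional $G$-module $V$, the complex $\mathcal K(\mathcal F(n)\otimes V)$ has cohomology $H^0(\mathcal F(n)\otimes V)^G$, in degree zero. Now $\mathcal F$ embeds in $\mathcal F(n)\otimes R_n^*$. Thus $H^i\mathcal K$ and $H^i(X,-)^G$ are both effaceable for $i>0$. They agree for $i=0$ by left exactness, so they are isomorphic. This gives
$$\operatorname{Hom}_G(V(\mu),H^d(X,\mathcal F))=H^d\operatorname{Hom}_{\mathfrak g}(C_\bullet(\mu),\check C(\mathcal F)).$$

*Step 3.* Take $\mathcal F=\mathcal O(E)$. A divisor $D\in\mathcal D$ meets $\bigcap_{j\in J}\{g_j\neq0\}$ exactly when $J\subset\Pi_D$. So $\operatorname{Hom}_{\mathfrak g}(M(\nu),\check C(\mathcal F))$ is $C(a)$ if $a=(\nu,E)\in A$, and is zero otherwise.

It remains to separate the $W'$-orbits. Let $Y$ be the principal bundle over the open $G$-orbit defined by $\bigoplus_E\mathcal O(E)$. It is homogeneous and spherical under $G\times\mathbb G_m^{\mathcal D}$, with weight lattice $A$, and the $f^a$ are functions on it.

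By Knop's Harish-Chandra isomorphism [Kn1], the invariant differential operators on $Y$ act on $f^a$ by the scalars $p(a+\rho)$. Here $p$ runs over the $W_X$-invariant polynomials on $\rho+A_{\mathbb C}$. These operators commute with $\mathfrak g$. Hence $c(a,a')\ne0$ forces $a'\in W_X\cdot a$, and then $a'\in W'\cdot a$. **Q.e.d.**

This also proves the first assertion of Theorem 1.2.

## 3. Borel orbits of maximal rank

Until Section 7 we work on $Y$, and $G,B,T$ denote their products with $\mathbb G_m^{\mathcal D}$. Let $O_0$ be the open $B$-orbit. The forms $a_D$, for $D$ a color, map $A$ onto a free abelian group with one coordinate for each color. The monoid $A^+$ on which they are nonnegative consists of the weights of regular eigenfunctions.

We use the following facts from [Kn2]; see also [Br4]. Let $O$ be a $B$-orbit of maximal rank, with weight lattice $A_O$. Every unit on $O$ is a $B$-eigenfunction. Let $\alpha$ be a simple root whose coroot is nonzero on $A_O$. Put $s=s_\alpha$ and $Z=P_\alpha O$. There are two possibilities.

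- **Type U.** $Z$ consists of an open orbit and a divisor, both of maximal rank, and $s$ exchanges them. We call the *step* from $O$ to $sO$ *down* if $O$ is the open one, and *up* otherwise.
- **Type T or N.** $O$ is open in $Z$, and $sO=O$. The complement consists of two divisors (T) or one (N), of smaller rank. The group $A_O\cap\mathbb Z\alpha$ is $\mathbb Z\alpha$ in type T and $2\mathbb Z\alpha$ in type N.

For $y$ in the open orbit of $Z$, consider the points $gB\in P_\alpha/B=\mathbb P^1$ such that $g^{-1}y$ is outside that orbit. There is one such *special point* in type U, and there are two in types T and N.

These rules define an action of $W$, with $A_{wO}=wA_O$. The stabilizer of $O_0$ is $W_X\ltimes W_L$.

On $A$, a simple coroot is the sum of the $a_D$ over the colors it moves, counted twice in type N. Thus $\Phi_L$ is the set of roots whose coroots vanish on $A$.

By the local structure theorem, the vector fields from $\mathfrak p_u\oplus\mathfrak a$ form a frame on $O_0$, for a suitable $\mathfrak a\subset\mathfrak t$. Since $\operatorname{Pic}Y=0$, there is a nowhere vanishing volume form $\omega$ on $Y$, necessarily a $G$-eigenvector. Its value on this frame is a unit on $O_0$. The weight $k\in A$ of this unit differs from $2\rho-2\rho_L$ by a character of $G$.

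**Lemma 3.1.** *Let $a\in A_{\mathbb Q}$ be an integral regular weight, and let $\beta\notin\Phi_L$. Let $w_L$ be the longest element of $W_L$. Then $z_\beta(a)$, $z_{w_L\beta}(a)$ and $\langle a+k/2,\beta^\vee\rangle$ have the same sign. In particular, this sign depends only on the ray spanned by $\beta^\vee|_A$.*

**Proof:** Let $\alpha$ be a simple root of $L$. The string of coroots from $\beta^\vee$ to $s_\alpha\beta^\vee$ is unbroken. Along it, the pairing with $a+\rho$ changes by one at each step and is never zero. So its sign is constant on $W_L\beta$. The third number is the mean of the first two. **Q.e.d.**

**Lemma 3.2.** *If a simple root $\alpha$ moves two colors $D^\pm$, then $a_{D^+}$ is not a multiple of a coroot on $A$.*

**Proof:** Otherwise some simple root $\alpha_1$ moves only $D^+$. Its type at $O_0$ is not U, since $D^+$ has smaller rank. In type N we would have $\langle\alpha,\alpha_1^\vee\rangle=2\alpha_{D^+}=2$, so $\alpha_1=\alpha$, which is absurd. **Q.e.d.**

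## 4. Transport along a step

### 4.1. Highest weight vectors supported on an orbit

Let $O$ have maximal rank and normal bundle $\mathcal N_O$. Normalize its eigenfunctions $f_O^e$ to be $1$ at a base point. Choose a $B$-eigensection $\delta_O^{\nu_0}$ of $\det\mathcal N_O$, of weight $\nu_0$. For $\nu$ in the affine space $\mathfrak P_O=\nu_0+A_O\otimes\mathbb C$, put
$$\delta_O^\nu=f_O^{\nu-\nu_0}\delta_O^{\nu_0}.$$
For the open orbit, $\mathfrak P_{O_0}=A_{\mathbb C}$ and we take $\delta^a_{O_0}=f^a$.

Let $M_O$ be the space of sections of the $\mathscr D$-module direct image, from $O$ to $Y$, of $\bigoplus_\chi\mathcal O_Of_O^\chi$, where $\chi\in(A_O\otimes\mathbb C)/A_O$. It is a module over the domain
$$\mathcal U=\mathbb C[Y]\rtimes U(\mathfrak g).$$
It is filtered by the order of normal derivatives, with symbols in $\operatorname{Sym}\mathcal N_O\otimes\det\mathcal N_O\cdot f_O^\chi$. The element $\delta_O^\nu\in M_O$ is a highest weight vector of weight $\nu$.

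Fix a step, and write $z=z_\alpha$ and $F=F_\alpha$. A bar denotes the linear part of an affine function. We use
$$[x]_n=x(x-1)\cdots(x-n+1)\quad(n\ge0),\qquad (y)_n=\Gamma(y+n)/\Gamma(y)\quad(n\in\mathbb Z).$$

**Lemma 4.1.** *We have $s\cdot\mathfrak P_O=\mathfrak P_{sO}$. Moreover:*

*(i) In type T or N, let $x^\pm(\nu)$ be the orders of $\delta_O^\nu$ along the divisors of $Z\setminus O$, with $x^+=x^-$ in type N. Then $x^++x^-=z-1$ and $\bar x^\pm(\alpha)=1$. There is $\kappa\ne0$ such that*
$$F^{z}\delta_O^\nu=\kappa^z[x^+]_z\,\delta_O^{s\cdot\nu}\qquad\text{whenever } z=z(\nu)\in\mathbb Z_{\ge0}.$$

*(ii) For a step down from $O$ to $O'$, the order of $\delta_O^\nu$ along $O'$ is $z(\nu)-1$. If this is an integer, there is a $\mathcal U$-linear map $\partial$ from the summand of $M_O$ containing $\delta_O^\nu$ to $M_{O'}$ with two properties. It is nonzero on any element whose symbol has a pole along $O'$. For $e\in A_O$ with $j=-z(\nu+e)\ge0$,*
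$$\partial\delta_O^{\nu+e}=\kappa(e)\frac{(-1)^j}{j!}F^j\delta_{O'}^{s\cdot(\nu+e)},$$
*where $\kappa$ is a character of $A_O$ independent of $\nu$.*

**Proof:** View $\delta=\delta_O^\nu$ as a multivalued section of the $P_\alpha$-equivariant bundle $\det\mathcal N_Z$. For $y\in Z$, consider the function $g\mapsto(g\delta)(y)$ on the group $SL_2$ of $\alpha$. It is a homogeneous function of degree $z-1$ of the first column of $g$. The orbit map $P_\alpha\to Z$ is smooth. So the orders of this function at the special points are the orders of $\delta$ along the corresponding divisors, and they add up to $z-1$.

(i) For $y\in O$, let $1/\eta_\pm$ be the coordinates of the special points. Then
$$(e^{tF}\delta)(y)=(1-\eta_+t)^{x^+}(1-\eta_-t)^{x^-}\delta(y).$$
Put $\eta=\eta_--\eta_+$. It is a unit of weight $-\alpha$, defined up to sign in type N. Replacing $y$ by $e^{-tF}y$ divides $\eta$ by $(1-\eta_+t)(1-\eta_-t)$. Hence $\bar x^\pm(\alpha)=1$.

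Since $x^-=z-1-x^+$, we have $[x^+]_i[x^-]_{z-i}=(-1)^{z-i}[x^+]_z$. Leibniz's rule gives $F^z\delta=[x^+]_z\,\eta^z\delta$. In type N both sides vanish for odd $z$. Take for $\kappa$ the value of $\eta$ at the base point.

(ii) The map $(t,y')\mapsto e^{-tF}y'$ from $\mathbb A^1\times O'$ to $Z$ is étale. In these coordinates $F=\partial_t$ and $\delta=t^{z-1}\varrho^\nu(y')$, where $\varrho^\nu$ vanishes nowhere. Trivialize the normal bundle of $O'$ in $Z$ by $F$. Then $\varrho^\nu$ becomes an eigensection of $\det\mathcal N_{O'}$ of weight $s\nu-\alpha=s\cdot\nu$. Also $\varrho^{\nu+e}=\kappa(e)f_{O'}^{se}\varrho^\nu$ for a character $\kappa$.

If $z(\nu)$ is an integer, the connection $\mathcal O_Of_O^{\nu-\nu_0}$ extends across $O'$. Let $\partial$ be the direct image of the map taking polar parts along $O'$, suitably scaled. The formula is the identity $t^{-j-1}=\frac{(-1)^j}{j!}\partial_t^j\,t^{-1}$.

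The first assertion of the lemma follows from these computations. **Q.e.d.**

### 4.2. Multipliers

To a step starting at $O$, and to $e\in A_O$, we attach a rational function $r_e$ on $\mathfrak P_O$.

- For a step down, $r_e=\kappa(e)\,(z)_{\bar z(e)}$.
- For a step up, $r_e(\nu)=1/r^{\rm down}_{se}(s\cdot\nu)$.
- In type T or N, $r_e(\nu)=t(\nu+e)/t(\nu)$, where $t=\kappa^z\,\Gamma(x^++1)/\Gamma(-x^-)$.

In each case
$$r_e(\nu)=(\text{a character of }e)\times\prod_y(y(\nu))_{\bar y(e)}. \tag{1}$$
The *factors* $y$ of the step are $z$ for a step down, $z+1$ for a step up, and the two functions $x^\pm+1$ in type T or N.

A step followed by its reverse has total multiplier $1$. The factors of the reverse step, evaluated at $s\cdot\nu$, are the $1-y(\nu)$.

The operator $\operatorname{ad}F$ is locally nilpotent on $\mathcal U$. So we may invert $F$, and $F^n\xi F^{-n}$ is polynomial in $n$ for each $\xi\in\mathcal U$.

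**Lemma 4.2.** *Let $\mathfrak Q\subset\mathfrak P_O$ be an affine subspace on which $z$ and the factors of the step are nonconstant. Let $e\in A_O$. Let $\Xi,\Xi':\mathfrak Q\to\mathcal U$ be polynomial maps such that*
$$F^{z(\nu+e)}\,\Xi(\nu)=\Xi'(\nu)F^{z(\nu)}\qquad\text{whenever } z(\nu)\in\mathbb Z. \tag{2}$$
*If $\Xi(\nu)\delta_O^\nu=c(\nu)\delta_O^{\nu+e}$ for a rational function $c$ on $\mathfrak Q$, then*
$$\Xi'(\nu)\delta_{sO}^{s\cdot\nu}=c(\nu)r_e(\nu)\,\delta_{sO}^{s\cdot(\nu+e)}.$$

**Proof:** After clearing denominators and dividing by the complex power of $f_{sO}$, the conclusion is a polynomial identity in $\nu$. It suffices to prove it on a Zariski dense set.

*Type T or N.* Apply (2) to $\delta_O^\nu$, at points where $z$ is a large integer and $[x^+]_z\ne0$. Lemma 4.1(i) gives the conclusion there.

These points are dense. This is clear if $x^+$ is not a function of $z$ on $\mathfrak Q$. Otherwise $x^+=pz+q$, with $p\ne0,1$ since $x^+$ and $x^-$ are nonconstant. Then $x^+\notin\{0,\dots,z-1\}$ for infinitely many positive integers $z$.

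*Step down.* Take $z(\nu)$ a very negative integer. Apply $F^{-z(\nu+e)}\Xi'=\Xi F^{-z(\nu)}$ to $\delta_{sO}^{s\cdot\nu}$ and use Lemma 4.1(ii). We obtain the conclusion multiplied by a power of $F$. But $F$ is transversal to $sO$, so it acts injectively on symbols, and hence on $M_{sO}$.

*Step up.* Let $v(\nu)$ be the difference of the two sides of the conclusion. When $z(\nu)$ is a large integer, (2) and Lemma 4.1(ii) give $\partial v(\nu)=0$.

Write $v(\nu)=f_{sO}^{s\cdot\nu-\nu_0}v_0(\nu)$. Then $v_0(\nu)$ stays in a fixed finite-dimensional space. The symbols of the nonzero elements of this space have bounded order along $O$. The order of the pole of $f_{sO}^{s\cdot\nu-\nu_0}$ tends to infinity with $z(\nu)$. So, for large $z(\nu)$, the equality $\partial v(\nu)=0$ forces $v(\nu)=0$. **Q.e.d.**

### 4.3. Independence of the path

Let $W^L=\{w\in W : w\Phi_L^+\subset\Phi^+\}$. A *path* to $w$ is a sequence $1=w_0,\dots,w_n=w$ in $W^L$ with $w_i=s_{\alpha_i}w_{i-1}$. It gives a sequence of steps starting at $O_0$. The *root* of the $i$-th step is $w_{i-1}^{-1}\alpha_i\notin\Phi_L$. We view its factors as functions on $A_{\mathbb C}$, through $a\mapsto w_{i-1}\cdot a$. For $e\in A$, put
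$$R_{w,e}(a)=\prod_i r_{w_{i-1}e}(w_{i-1}\cdot a).$$
By (1),
$$R_{w,e+e'}(a)=R_{w,e}(a)R_{w,e'}(a+e). \tag{3}$$

**Proposition 4.3.** *The function $R_{w,e}$ does not depend on the path. It is a polynomial if $e\in A^+$. For $v\in W^L$ and $w\in W_X$,*
$$R_{vw,e}(a)=R_{v,we}(w\cdot a)\,R_{w,e}(a). \tag{4}$$

**Proof:** Let $e\in A^+$, and let $V\subset\mathbb C[Y]$ be the simple module generated by $f^e$. For dominant integral $\nu$, let $F_w(\nu)\in U(\mathfrak n^-)$ give the normalized embedding $M(w\cdot\nu)\subset M(\nu)$. We construct polynomial maps $\Psi_w:\mathfrak t^*\to\mathcal U$ such that, for these $\nu$,
$$\Psi_w(\nu)F_w(\nu)=F_w(\nu+e)f^e. \tag{5}$$
This equation determines $\Psi_w$.

Start with $\Psi_1=f^e$. If $sw>w$, put
$$\Psi_{sw}(\nu)=F^{z(w\cdot(\nu+e))}\,\Psi_w(\nu)\,F^{-z(w\cdot\nu)}.$$
This is a polynomial map to $\mathcal U[F^{-1}]$ and it satisfies (5).

To see that it has values in $\mathcal U$, identify $V\,U(\mathfrak n^-)$ with $V\otimes M(\nu)$. The translation functor from $\nu$ to $\nu+e$ takes $M(sw\cdot\nu)\subset M(\nu)$ to $M(sw\cdot(\nu+e))\subset M(\nu+e)$ [Hu, §7.6]. Hence $F_{sw}(\nu+e)f^e\in V\,U(\mathfrak n^-)F_{sw}(\nu)$. So $\Psi_{sw}(\nu)\in\mathcal U$ for dominant integral $\nu$, and then for all $\nu$ by density.

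Apply Lemma 4.2 along any reduced word of $w\in W^L$, with $\mathfrak Q=\mathfrak P_O$. We get
$$\Psi_w(a)\,\delta_{wO_0}^{w\cdot a}=R_{w,e}(a)\,\delta_{wO_0}^{w\cdot(a+e)}.$$
So $R_{w,e}$ is a polynomial and is the same for all reduced words.

Each step of an arbitrary path either increases the length or is the reverse of a step that does. This proves independence for $e\in A^+$, and (3) extends it to $A$. Finally, $W^Lw=W^L$ for $w\in W_X$, so (4) follows by concatenating paths. **Q.e.d.**

## 5. The factors of a spherical root

Say that an affine function $y$ on $A_{\mathbb C}$ is *attached* to a root $\beta\notin\Phi_L$ if:

- $\bar y$ is a positive multiple of $\beta^\vee|_A$;
- for integral regular $a\in A_{\mathbb Q}$ with $y(a)\in\mathbb Z$, we have $y(a)>0$ exactly when $z_\beta(a)>0$.

The functions $z_\beta$, $z_\beta+1$ and $(z_\beta+1)/2$ are attached to $\beta$.

**Proposition 5.1.** *Let $\gamma\in\Sigma$. If $\gamma$ is of type (a), then $s_\gamma$ is one step, with factors $a_{D^\pm}+1$. Otherwise $s_\gamma$ has a reduced word in $W$ all of whose factors are attached to inversions of $s_\gamma$. If $s_\gamma$ is a reflection of $W$, this word may be taken palindromic.*

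**Proof:** Suppose that a step of a reduced word of $s_\gamma$ has type T or N, and let $\beta$ be its root. Then $\beta\in\Lambda_{\mathbb Q}$ and $s_\beta$ fixes $O_0$, so $s_\beta$ is a reflection of $W_X$. Since the simple reflection $s_\gamma$ inverts $\beta$, the root $\beta$ is proportional to $\gamma$, and $s_\gamma=s_\beta$.

Steps of type U cause no difficulty, so we may assume $s_\gamma=s_\beta$. If $\beta$ is simple, the assertion is Lemma 4.1(i). Assume it is not, and write a reduced word $s_\beta=u^{-1}s_\alpha u$. Only the middle step, at $O=uO_0$, has type T or N. We must study its exponents $x^\pm$, viewed as functions on $A_{\mathbb C}$.

*Step 1: choice of $u$.* Let $I$ be the support of $\beta$. We use the classification of wonderful varieties of rank one [Ak], [Wa, Table 1]. It shows that $I\setminus\Phi_L$ is either one root $\alpha'$, or two roots as in the following table.

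| Type of $I$ | $\beta$ | $\alpha'$ | other root |
|---|---|---|---|
| $A_n$, $B_n$ | $\alpha_1+\dots+\alpha_n$ | $\alpha_1$ | $\alpha_n$ |
| $C_n$ | $\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ | $\alpha_2$ | $\alpha_1$ |
| $G_2$ | $\alpha_1+\alpha_2$ | $\alpha_2$ | $\alpha_1$ |

In the first case put $I'=I$. In the second, take for $u$ the element $s_{n-1}\cdots s_1$, $s_2\cdots s_n\cdots s_2$ or $s_2$, according to the row. Then $\alpha$ is the other root, and we put $I'=I\setminus\{\alpha\}$. In both cases
$$u\in W_{I'},\qquad I'\setminus\Phi_L=\{\alpha'\},\qquad(\beta,\alpha')>0.$$

*Step 2: all steps of $u$ go down.* The orbit $O\subset P_{I'}O_0$ can be raised to $O_0$ by roots of $I'$. These steps have type U because $O$ has maximal rank. So $O=u_0O_0$ for some $u_0\in W_{I'}\cap W^L$ with $\ell(u_0)=\operatorname{codim}O\le\ell(u)$.

The element $u_0^{-1}u\in W_X$ fixes the sum of the fundamental coweights outside $I'$, which is nonnegative on $\Sigma$. It is therefore a product of reflections $s_{\gamma'}$ with $\gamma'\in\Sigma$ supported in $I'$.

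Such a $\gamma'$ is orthogonal to $\Phi_L$, so it involves $\alpha'$, and $(\gamma',\gamma)>0$. Thus $\gamma'=\gamma$, and $u_0$ is $u$ or $us_\beta=s_\alpha u$. Comparing lengths gives $u_0=u$.

*Step 3: two inequalities.* We claim that
$$x^\pm\ge0\ \text{ on }A^+,\qquad x^\pm(-k)<0. \tag{6}$$

For a step down from $O_1$ to $O_2$, with simple reflection $s$ and root group $N_s$, the map $(n,y)\mapsto n\dot sy$ is a bijection $N_s\times O_2\to O_1$. By induction, we get an isomorphism
$$(N^-\cap\dot uN\dot u^{-1})\times O\longrightarrow\dot uO_0 .$$
Here $\dot uO_0$ is the translate by a representative of $u$; compare [Br4, §4].

So the vector fields of this unipotent group define a regular section of $\det\mathcal N_Z$ on $Z=P_\alpha O$. It vanishes nowhere on $O$ and has weight $u\rho-\rho$. Its product with $\dot uf^a$ is a nonzero multiple of $\delta_O^{u\cdot a}$. This proves the first inequality.

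The vector fields from $(\mathfrak n\cap u\mathfrak p_u)\oplus u\mathfrak a$ are independent on $\dot uO_0$. They are tangent to $O$, and their number is $\dim O$. Contracting $\omega$ with them gives a section of $\det\mathcal N_Z^*$ that vanishes nowhere on $O$. It vanishes on $Z\setminus O$, to which these fields are tangent. Its weight is $uk-(u\rho-\rho)$, so its inverse is a multiple of $\delta_O^{u\cdot(-k)}$. This proves the second inequality.

*Step 4: the linear part.* The first step of $u$ has root $\alpha'$. It leads to a color $D'$ with $a_{D'}=\langle a,\alpha'^\vee\rangle$, and $O\subset D'$. Let $e\in A^+$ satisfy $e_{D'}=0$. Then $\dot u$ fixes the line $\mathbb Cf^e$. Consider the binary form
$$\phi_y(g)=f^e(g^{-1}y)$$
on the group $SL_2$ of $\alpha$. For $y\in O$, its zeros have multiplicities $\bar x^+(e)$ and $\bar x^-(e)$. We show that it has at most one distinct zero for $y\in D'$. This is a closed condition on $y$.

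If $\alpha\in I'$, the form has degree zero. If $\alpha$ has type U at $O_0$, the condition holds on $O_0$, hence everywhere.

Otherwise $\alpha\notin I'$ has type T or N at $O_0$. Then $\alpha$ is orthogonal to $\Phi_L$, so it is adjacent to $\alpha'$, since $I$ is connected. The function $\eta^2$ of Lemma 4.1, taken on $O_0$, has order $-2\langle\alpha,\alpha'^\vee\rangle>0$ along $D'$. Since $f^e$ is nonzero at a general point of $D'$, the zeros of $\phi_y$ coincide there.

Thus $\bar x^+\bar x^-$ vanishes on $A^+\cap\ker a_{D'}$, which is Zariski dense in $\ker a_{D'}$. After exchanging the labels if necessary, $\bar x^+=p\,\alpha'^\vee$ on $A$. We have $p\neq0$ because $\bar x^+(\beta)=1$, and $p>0$ by (6).

*Step 5: signs.* Let $a\in A_{\mathbb Q}$ be integral and regular. If $z_{\alpha'}(a)>0$, then $x^+(a)\ge x^+(0)\ge0$. If $z_{\alpha'}(a)<0$, Lemma 3.1 gives
$$\langle a+k,\alpha'^\vee\rangle-1=z_{w_L\alpha'}(a)<0,$$
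so $x^+(a)\le x^+(-k)<0$. Hence $x^++1$ is attached to $\alpha'$.

Since $x^-(a)+1=-x^+(s_\beta\cdot a)$, the other factor is attached to $-s_\beta\alpha'$. Both roots are inversions of $s_\beta$. **Q.e.d.**

**Corollary 5.2.** *If $a$ and $a+e$ are regular elements of $A$ with the same sign type, then $R_{w,e}$ is defined and nonzero at $a$ for every $w\in W_X$.*

**Proof:** Take a path to $w$ made of the words of Proposition 5.1. For each factor $y$, the numbers $y(a)$ and $y(a+e)$ are both nonintegers, both positive integers, or both nonpositive integers. In each case $(y(a))_{\bar y(e)}$ is finite and nonzero. **Q.e.d.**

## 6. Proof of the main theorems

### 6.1. A product formula

Let $a\to a'=a-m\beta$ be a cover with $s_\beta\in W_X$.

**Lemma 6.1.** *If $\beta'\ne\beta$ is an inversion of $s_\beta$, then $z_{\beta'}(a)$ and $z_{-s_\beta\beta'}(a)$ have opposite signs. No positive root other than $\beta$ has a coroot that is a nonzero multiple of $\beta^\vee$ on $A$.*

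**Proof:** The difference $\ell(a')-\ell(a)=1$ is the sum of the signs of $z_{\beta'}(a)$ over the inversions of $s_\beta$. The inversions other than $\beta$ form pairs, and
$$z_{\beta'}(a)+z_{-s_\beta\beta'}(a)=m\langle\beta,\beta'^\vee\rangle>0.$$
Each pair contributes $0$ or $2$, hence $0$. By Lemma 3.1, a root excluded by the second assertion would give a pair contributing $2$. **Q.e.d.**

Write a reduced word $s_\beta=s_{\gamma_1}\cdots s_{\gamma_j}\cdots s_{\gamma_1}$ in $W_X$. Expand it by Proposition 5.1 into a palindromic path $s_\beta=v^{-1}s_\alpha v$. Let $x^+$ and $\kappa$ belong to its middle step, and put
$$\mathfrak Q=\{b\in A_{\mathbb C} : z_\beta(b)=m\}.$$
The equation $\Theta_{\beta,m}(b)f^b=c_m(b)f^{b-m\beta}$ defines a polynomial $c_m$ on $\mathfrak Q$, with $c_m(a)=c(a,a')$.

**Proposition 6.2.** *On $\mathfrak Q$ we have*
$$c_m=\frac{\kappa^m\,[x^+]_m}{R_{v,-m\beta}}, \tag{7}$$
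*and none of the linear functions in this expression is identically zero on $\mathfrak Q$. If $e\in A$ and $m'=m+\langle e,\beta^\vee\rangle>0$, then on $\mathfrak Q$*
$$c_{m'}(b+e)=R_{s_\beta,e}(b)\,c_m(b). \tag{8}$$

**Proof:** For $i<j$, the root $s_{\gamma_{i-1}}\cdots s_{\gamma_1}\beta$ is positive and is not an inversion of $s_{\gamma_i}$. In the middle word, only the middle step has root $\pm\beta$. Hence no step of $v$ has root $\pm\beta$, and the factors of $v$ are of type (a) or are attached to roots other than $\pm\beta$. By Lemmas 6.1 and 3.2, the functions $z$ and the factors of all these steps are nonconstant on $\mathfrak Q$.

The same holds for the factors of the middle step, with one exception: $s_{\gamma_j}$ may be a simple reflection of type N. In that case $m$ is even, and $x^\pm=(m-1)/2$ is not an integer.

At the orbit $vO_0$, the Shapovalov element is $F_\alpha^m$. By Lemma 4.1, it acts with coefficient $\kappa^m[x^+]_m$.

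For a step $s$ and a positive root $\beta'$ not inverted by $s$, the pair
$$\Xi(\nu)=\Theta_{\beta',m}(\nu),\qquad\Xi'(\nu)=\Theta_{s\beta',m}(s\cdot\nu)$$
satisfies (2) with $e=-m\beta'$. Indeed, for large $z$ both sides give the same normalized Verma embedding, and the general case follows by density. Applying Lemma 4.2 backwards along $v$ proves (7).

Since $s_\beta e-e\in A$, we have $m'\beta\in A$, and (7) holds for $m'$ as well. By (3),
$$R_{v,e}(b)\,R_{v,-m'\beta}(b+e)=R_{v,-m\beta}(b)\,R_{v,s_\beta e}(s_\beta\cdot b).$$
Therefore
$$\frac{c_{m'}(b+e)}{c_m(b)}=\frac{r_{ve}(v\cdot b)\,R_{v,e}(b)}{R_{v,s_\beta e}(s_\beta\cdot b)},$$
where $r$ is the multiplier of the middle step. The numerator is $R_{vs_\beta,e}(b)$, so (4) gives (8). **Q.e.d.**

### 6.2. Proof of Theorem 1.1

By Proposition 2.1, we must show that $K(a)\simeq K(a+e)$ when $a$ and $a+e$ have the same sign type.

For $w\in W'$ we have $C(w\cdot a)=C(w\cdot(a+e))$. The lengths, the covers and the BGG signs also agree, since they depend only on the Weyl chamber.

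Put $g(w)=R_{w,e}(a)$. This number is finite and nonzero by Corollary 5.2. For a cover $w\cdot a\to w'\cdot a$, formulas (8) and (4) give
$$c\big(w\cdot(a+e),\,w'\cdot(a+e)\big)=\frac{g(w')}{g(w)}\;c(w\cdot a,\,w'\cdot a).$$
Multiplication by $g(w)$ on the summand indexed by $w$ is the required isomorphism. **Q.e.d.**

### 6.3. Proof of Theorem 1.2

Put $\sigma(y)=1$ if $y\in\mathbb Z_{>0}$, $\sigma(y)=-1$ if $y\in\mathbb Z_{\le0}$, and $\sigma(y)=0$ otherwise. The function $(y)_n$ has order $\frac12(\sigma(y+n)-\sigma(y))$ at $y$. Counting the linear functions in (7) that vanish at $a$, we find
$$\operatorname{ord}_a c_m=\tfrac12\sum_y\sigma(y(a)). \tag{9}$$
Here $y$ runs over the factors of the whole palindromic path. The factors of type (a) contribute exactly the sum in the theorem. We show that the others contribute zero.

Let $\mathsf r$ be a ray spanned by the restriction of a coroot to $A$. Call it positive if the coroot is. Among the factors that are integer-valued on $A$, let $n(\mathsf r)$ be the number with linear part in $\mathsf r$, minus the number with linear part in $-\mathsf r$. By Lemma 3.2, no factor of type (a) is counted.

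Let $\operatorname{sgn}(\mathsf r)$ be the sign at $a$ given by Lemma 3.1. By Proposition 5.1, the remaining part of (9) is
$$\tfrac12\sum_{\mathsf r>0}n(\mathsf r)\operatorname{sgn}(\mathsf r).$$

The numbers $n(\mathsf r)$ have two properties.

1. $n(-s_\beta\mathsf r)=n(\mathsf r)$. Indeed, the list of factors of the palindromic path is stable under replacing $y(b)$ by $1-y(s_\beta\cdot b)$.
2. $n(\mathsf r)\ge0$ for positive $\mathsf r$. To see this, choose $b\in A$ and $e\in A^+$ so that a generator of $\mathsf r$ is very negative at $b$ and very positive at $b+e$. Then $n(\mathsf r)$ is the order of $R_{s_\beta,e}$ along the hyperplane $b+\ker\mathsf r$. This function is a polynomial by Proposition 4.3.

If $\mathsf r$ and $s_\beta\mathsf r$ are both positive, these properties force $n(\mathsf r)=0$. The ray of $\beta^\vee$ has $n=0$ by the proof of Proposition 6.2. The other positive rays form pairs $\{\mathsf r,-s_\beta\mathsf r\}$. The two rays of a pair have the same $n$, and opposite signs by Lemma 6.1. So the sum is zero. **Q.e.d.**

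**Remark:** Both theorems extend to line bundles on any spherical variety, complete or not. Spherical singularities are rational. We may therefore replace the variety by $X\setminus\Delta$, where $X$ is smooth and projective and $\Delta$ is a $G$-stable divisor. Pass to the limit over the sheaves $\mathcal O(E+n\Delta)$ in Proposition 2.1. The only change is that the components of $\Delta$ are omitted from the definition of $C(a)$.

## 7. Applications

### 7.1. Dependence on the divisor

A subset of a lattice is *semilinear* if it is a finite union of intersections of rational polyhedra with cosets of sublattices.

**Theorem 7.1.** *Fix $X$ and $d$.*

*(i) The multiplicity of $V(\mu)$ in $H^d(X,\mathcal O(E))$ takes finitely many values, each on a semilinear set of pairs $(\mu,E)$.*

*(ii) The set of $E$ with $H^d(X,\mathcal O(E))\ne0$ is semilinear.*

*(iii) There is a finite partition of $\mathbb Z^{\mathcal D}$ by rational polyhedra, on each part of which $h^d(X,\mathcal O(E))$ is a quasi-polynomial.*

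**Proof:** Each sign type is defined by linear inequalities. The multiplicity equals
$$\frac1{|W'|}\sum b^d\big(\tau(w\cdot\mu,E)\big),$$
summed over the $w\in W$ with $(w\cdot\mu,E)\in A$. This gives (i). Part (ii) follows, since projections of semilinear sets are semilinear [Wo, Theorem 1.5].

By Weyl's dimension formula,
$$h^d(X,\mathcal O(E))=\frac1{|W'|}\sum_\tau b^d(\tau)\sum_{a\in A_E,\ \tau(a)=\tau}\ \prod_{\beta>0}\frac{|z_\beta(a)|}{z_\beta(0)}.$$
When $b^d(\tau)\ne0$ the inner sum is finite, because $X$ is projective. Up to a constant, it counts the lattice points $(a,(n_\beta))$ with $a\in A_E$, $\tau(a)=\tau$ and $1\le n_\beta\le|z_\beta(a)|$. Such counting functions are piecewise quasi-polynomial in $E$ [Wo, Theorem 1.10]. **Q.e.d.**

### 7.2. Cases without cancellation

**Corollary 7.2.** *Suppose that, whenever a spherical root is proportional to a root $\beta$, this root is not simple and its support has only one element outside $\Phi_L$. Then*
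$$H^d(X,\mathcal O(E))\simeq\bigoplus_{a\in A_E^{\rm reg}}V(a^+)\otimes H^{d-\ell(a)}(\Pi,\Pi_a).$$

**Proof:** For such a $\beta$, the coroot is proportional on $A$ to that of a different, simple root. The property of having another root with proportional coroot is preserved by $W_X$. By Lemma 6.1, no cover has $s_\beta\in W_X$. **Q.e.d.**

This applies to all projective embeddings of $F_4/Spin_9$ and of $Sp_{2n}/Sp_{2p}\times Sp_{2n-2p}$, for every $p$. The wonderful compactification with $p=2$ is the case of equality treated in [T3].

### 7.3. Complete symmetric varieties

The spherical roots of a complete symmetric variety have the form $\alpha-\theta(\alpha)$. None is a simple root, so none is of type (a). Theorem 1.2 gives the following, for special and nonspecial bundles alike.

**Corollary 7.3.** *On a complete symmetric variety, every cover inside a $W'$-orbit has a nonzero coefficient.*

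Suppose that $X$ is not exceptional, with colors $C_i$ and boundary divisors $D_i$. Then $\Pi$ is combinatorially a cube in which $\Pi_{C_i}$ is opposite to $\Pi_{D_i}$. So $H^*(\Pi,\Pi_a)$ vanishes unless
$$\{i : a_{C_i}<0\}=\{i : a_{D_i}<0\}.$$
If both sets equal $J$, it is one-dimensional, in degree $|J|$.

Filtering $K(a)$ by length therefore gives the upper bound of [T3]. By Corollary 7.3, this bound is strict, in any rank, as soon as two contributing weights in one $W'$-orbit form a cover and have the same $J$.

For complete conics, $W'=\{1,s_{\alpha_1+\alpha_2}\}$. The only possible cancellation is then between lengths $1$ and $2$. This is the cancellation between $H^2$ and $H^3$ found in [T3].

For complete quadrics in any dimension, all steps have type N, and the base point can be chosen so that every $\kappa$ is $1$. Formula (7) becomes
$$c_m=\prod_{\beta'>0,\ s_\beta\beta'<0}\frac{\Gamma\big((1+z_{\beta'})/2\big)}{\Gamma\big((1-z_{\beta'})/2\big)},$$
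evaluated by continuity on the hyperplane $z_\beta=m$.

**Remark:** In general the nonzero coefficients cannot all be rescaled to $1$, so Theorem 1.1 does not follow from Theorem 1.2. Take $SL_2^3/SL_2$. In affine coordinates $t_i$ on $(\mathbb P^1)^3$, with $i\in\mathbb Z/3$, we have $F_i=\partial/\partial t_i$. The eigenfunction of weight $-\alpha_i$ is
$$\eta_i=\frac1{t_i-t_{i+1}}-\frac1{t_i-t_{i-1}},$$
and $F_{i\pm1}\eta_i=\pm(t_i-t_{i\pm1})^{-2}$. The six covers between lengths $1$ and $2$ form a hexagon, and the alternating product of their coefficients is $-1$. Theorem 1.1 shows that such invariants, too, are constant on each sign type.
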